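\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\rP}{\mathrm P}
\newcommand{\rQ}{\mathrm Q}
\newcommand{\dv}{\operatorname{div}_{\rho}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\rem}{\mathrm{rem}}

\title{Two-Sample Homogeneity Test via Unregularized Optimal Transport:\\ Null Limit Laws in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

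\begin{document}
\maketitle

\begin{abstract}
Ma, Liu and Zhuang compare two samples through the squared $L^2$-distance between their entropic transport maps from a common reference law, with the regularization held fixed. This paper removes the regularization. For every smooth positive density on a smooth uniformly convex body, and in every dimension $d\ge2$, we find the null limit law of the statistic built from the two empirical Brenier maps. After centering, it converges to a weighted sum of centered chi-square variables when $d=2,3$. When $d\ge4$ it is asymptotically normal, with a variance that diverges like $n^{1-4/d}$ up to logarithmic factors. The permutation test has explicit nontrivial power against root-$n$ alternatives for $d\le3$, whereas for $d\ge4$ balanced root-$n$ alternatives leave the limit unchanged. The one-sample version contains the null limit law of the empirical quadratic Wasserstein cost as a special case. The proof combines a Lipschitz estimate for the graph Laplacian of the transport cells with an averaging argument based on commuting measure-preserving flows.
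\end{abstract}

\section{Introduction}

\subsection{Literature review on testing with transport maps}

Let independent samples of sizes $n$ and $m$ be drawn from laws $\rP$ and $\rQ$ on $\R^d$, and consider
\[
H_0:\rP=\rQ\qquad\text{against}\qquad H_1:\rP\ne\rQ .
\]
On the line one can compare the two empirical quantile functions in $L^2$. In higher dimension the role of the quantile function is played by the Brenier map from a reference law $\rho$ \citep{CGHH}. The $L^2(\rho)$-distance between two such maps is the linearized optimal transport distance \citep{Wang}. The resulting statistic has no regularization parameter, and the difference of the maps shows where the laws differ. To our knowledge, its null distribution has not been found for continuous data in any dimension $d\ge2$.

\citet{GS} study a close variant, in which both maps are composed with the pooled rank map, and obtain consistency and rates. \citet{MLZ} replace the Brenier maps by entropic maps. For fixed regularization $\varepsilon>0$ these are Hadamard differentiable \citep{Goldfeld}, and the delta method gives a Gaussian quadratic-form limit. This route is closed at $\varepsilon=0$. The empirical map is then piecewise constant, and its $L^2$-error is of larger order than $n^{-1/2}$.

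Limit theorems without entropic regularization are available for smoothed maps \citep{Manole}, spatially averaged displacements \citep{GH}, potentials \citep{GMS}, and functionals with a nonvanishing first variation \citep{Kono}. They do not determine the fluctuations of a squared norm under the null. The closest results concern the one-sample cost $W_2^2(\rP_n,\rP)$, whose null law is raised in Problem~3 of \citet{survey}. \citet{Ledoux} obtained a limit for heat-smoothed samples when $d\le3$. \citet{FM} treated the unsmoothed cost for $d=2,3,4$, and \citet{Feng} for $d\ge5$, both for the uniform law on the flat torus. These two papers use translation invariance, and they use the fact that the cost is the value of an optimization problem. Neither property holds for the distance between two empirical maps to a general distribution.

\subsection{Our contributions}

We work with general smooth reference and sampling densities on convex domains with boundary.
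\begin{itemize}
\item For $d=2,3$ the centered two-sample statistic has a weighted chi-square limit. Its weights are given by the linearized Monge--Amp\`ere operator (Theorem~\ref{thm:low}).
\item For every $d\ge4$ it is asymptotically normal, and we determine its variance up to logarithmic factors (Theorem~\ref{thm:high}).
\item The same laws hold for the integrated squared error of a single empirical map. As a by-product, the limit laws of \citet{FM} and \citet{Feng} extend to nonuniform densities on Euclidean domains (Theorem~\ref{thm:gof}).
\item We compute the local power of the permutation test for $d\le3$, and show that sensitivity to balanced root-$n$ alternatives is lost from $d=4$ on (Corollaries~\ref{cor:local} and~\ref{cor:perm}).
\end{itemize}

\subsection{The argument at a glance}

The proof has three steps. First, we raise the weight of one observation from zero to one. An adjoint equation on the graph of transport cells splits the change of the statistic into the increment of a degenerate $U$-statistic, a term of the order of the squared cell size, and an interaction term. The last one records that the cells of one sample slide relative to those of the other. Second, we show that the interaction averages out, although its absolute size is far too large. Locally it is the derivative of a bounded quantity along a flow that preserves the law of the sample, and flows with disjoint supports commute. Third, we bound the effect of a second observation on these terms, and conclude by the Efron--Stein inequality and a martingale central limit theorem.

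Several ingredients are borrowed. The linearization is due to \citet{CLPS} and its heat regularization to \citet{AST}. Interpolation of masses, the cell Laplacian and a martingale limit theorem are combined by \citet{Feng} for the torus cost. Our deterministic estimates are in the spirit of the large-scale regularity theories of \citet{AL} and \citet{GHO}. They use the consistency of finite volume schemes \citep{EGH} and an $L^2$-to-$L^\infty$ argument of the type in \citet{BJR}.

Section~\ref{sec:ot} introduces the maps and the assumptions, and Section~\ref{sec:test} the statistic. Section~\ref{sec:theory} states the results, and Section~\ref{sec:conc} discusses them. The proofs are in the appendices.

\section{Optimal transport from a common reference}\label{sec:ot}

Let $\rho$ be a probability measure on a compact convex set $\Omega\subset\R^d$, with a density also denoted by $\rho$. For a compactly supported law $\mu$, the Brenier map $T_\mu=\nabla\phi_\mu$ is the $\rho$-a.e.\ unique gradient of a convex function that pushes $\rho$ forward to $\mu$.

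\medskip\noindent\textbf{Empirical version.}
If $\mu=\sum_j\mu_j\delta_{x_j}$, then $\phi_\mu(u)=\max_j(u\cdot x_j-\psi_j)$ for suitable numbers $\psi_j$. The map $T_\mu$ equals the \emph{site} $x_j$ on the convex \emph{cell}
\[
\Omega_j=\{u\in\Omega:\phi_\mu(u)=u\cdot x_j-\psi_j\},\qquad \rho(\Omega_j)=\mu_j .
\]

\begin{assumption}[Smoothness]\label{ass:smooth}
The dimension is $d\ge2$. The laws $\rho$ and $\rP$ have strictly positive $C^\infty$ densities on convex bodies $\Omega$ and $\mathcal X$, whose boundaries are smooth with positive principal curvatures.
\end{assumption}

\begin{assumption}[Comparable sample sizes]\label{ass:bal}
$n,m\to\infty$ with $n/(n+m)\to\lambda\in(0,1)$.
\end{assumption}

\begin{remark}[Role of the assumptions]
Under Assumption~\ref{ass:smooth}, the map $T:=T_\rP=\nabla\phi$ is a $C^\infty$ diffeomorphism of $\Omega$ onto $\mathcal X$ \citep{Caff,Urbas}. In particular $A:=\nabla^2\phi$ is smooth and uniformly positive definite. The reference law of \citet{MLZ}, uniform on the unit ball, is covered.
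\end{remark}

\section{Two-sample homogeneity testing problem}\label{sec:test}

Since $T_\mu$ determines $\mu$, the null holds exactly when $T_\rP=T_\rQ$ $\rho$-a.e.

\medskip\noindent\textbf{Empirical test statistic.}
Let $\rP_n$ and $\rQ_m$ be the empirical measures of the samples $X_1,\dots,X_n$ and $Y_1,\dots,Y_m$. We study
\[
\mathcal T_{n,m}=r_{n,m}\int_\Omega|T_{\rP_n}-T_{\rQ_m}|^2\,d\rho,\qquad r_{n,m}=\frac{nm}{n+m}.
\]
This is the statistic of \citet{MLZ} at $\varepsilon=0$.

\medskip\noindent\textbf{Linearized operator.}
Put $\dv V=\rho^{-1}\nabla\cdot(\rho V)$. Let $Lf=\dv(A^{-1}\nabla f)$, with the boundary condition that $A^{-1}\nabla f$ is tangent to $\partial\Omega$. Let $G=(-L)^{-1}$ on the mean-zero subspace of $L^2(\rho)$, and define $\mathcal K$ on this subspace by
\[
\langle f,\mathcal Kg\rangle=\int_\Omega\nabla Gf\cdot\nabla Gg\,d\rho .
\]
As quadratic forms, $\mathcal K$ and $G$ are comparable. By the min--max principle and Weyl's law, the eigenvalues of $\mathcal K$ satisfy $\omega_k\asymp k^{-2/d}$. We write $(f_k)$ for an orthonormal eigenbasis. Note that $\sum\omega_k=\infty$ for all $d\ge2$, while $\sum\omega_k^2<\infty$ exactly when $d\le3$.

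\section{Asymptotic theory of the transport-map test}\label{sec:theory}

\subsection{Null limit distribution}

Let $(Z_k)$ be independent standard normal variables.

\begin{theorem}[Dimensions two and three]\label{thm:low}
Suppose that Assumptions~\ref{ass:smooth} and~\ref{ass:bal} hold and $d\in\{2,3\}$. Under $H_0$,
\[
\mathcal T_{n,m}-\E\mathcal T_{n,m}\rightsquigarrow\sum_{k\ge1}\omega_k(Z_k^2-1),
\qquad
\Var(\mathcal T_{n,m})\to2\sum_{k\ge1}\omega_k^2 .
\]
\end{theorem}

\begin{theorem}[Dimensions four and higher]\label{thm:high}
Suppose that Assumptions~\ref{ass:smooth} and~\ref{ass:bal} hold and $d\ge4$. Under $H_0$,
\[
\frac{\mathcal T_{n,m}-\E\mathcal T_{n,m}}{\sqrt{\Var(\mathcal T_{n,m})}}\rightsquigarrow\mathcal N(0,1).
\]
Moreover, there are constants $c,C>0$ such that, for large $n$,
\[
\max\{c\log n,\ n^{1-4/d}(\log n)^{-C}\}\le\Var(\mathcal T_{n,m})\le n^{1-4/d}(\log n)^{C}.
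\]
\end{theorem}

\begin{remark}[Centering is necessary]
Both limits are unbounded below, whereas $\mathcal T_{n,m}\ge0$. Hence $\E\mathcal T_{n,m}\to\infty$ for every $d\ge2$, in contrast with the case of fixed regularization.
\end{remark}

\begin{theorem}[Goodness of fit]\label{thm:gof}
Under Assumption~\ref{ass:smooth}, the conclusions of Theorems~\ref{thm:low} and~\ref{thm:high} hold with $\mathcal T_{n,m}$ replaced by $n\int|T_{\rP_n}-T_\rP|^2d\rho$. In particular, taking $\rho=\rP$, they hold for $nW_2^2(\rP_n,\rP)$. In that case the $\omega_k^{-1}$ are the nonzero Neumann eigenvalues of $-\dv\nabla$.
\end{theorem}

\subsection{Local alternatives}

Let $h_1,h_2$ be bounded functions with $\rP$-mean zero. Suppose that the two samples have densities
\begin{equation}\label{eq:local}
1+h_1/\sqrt{r_{n,m}}\qquad\text{and}\qquad 1+h_2/\sqrt{r_{n,m}}
\end{equation}
with respect to $\rP$. Put $\theta_k=\int f_k\,(h_1-h_2)\circ T\,d\rho$. A subscript $0$ marks moments computed under the null.

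\begin{corollary}[Local asymptotic distribution]\label{cor:local}
Suppose that Assumptions~\ref{ass:smooth} and~\ref{ass:bal} hold and the samples follow \eqref{eq:local}. If $d\le3$, then
\[
\mathcal T_{n,m}-\E_0\mathcal T_{n,m}\rightsquigarrow\mathcal W_\theta:=\sum_{k\ge1}\omega_k\{(Z_k+\theta_k)^2-1\}.
\]
If $d\ge4$, $n=m$ and $h_1=-h_2$, then $(\mathcal T_{n,m}-\E_0\mathcal T_{n,m})/\sqrt{\Var_0(\mathcal T_{n,m})}\rightsquigarrow\mathcal N(0,1)$, as under the null.
\end{corollary}

\subsection{Permutation calibration}

The centering and the weights are unknown, but they need not be estimated. The permutation test rejects when $\mathcal T_{n,m}$ exceeds the $(1-\alpha)$-quantile of its values over all relabelings of the pooled sample. By exchangeability it has level $\alpha$ in every dimension and for all sample sizes.

\begin{corollary}[Size and power of the permutation test]\label{cor:perm}
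Suppose that Assumptions~\ref{ass:smooth} and~\ref{ass:bal} hold and $d\le3$. Let $c_\alpha$ be the $(1-\alpha)$-quantile of $\mathcal W_0$. Under \eqref{eq:local}, the rejection probability converges to $\Prob(\mathcal W_\theta>c_\alpha)$. This limit equals $\alpha$ if $h_1=h_2$ $\rP$-a.s., and is strictly larger otherwise.
\end{corollary}

\section{Conclusion and discussion}\label{sec:conc}

Tests based on transport maps have a limit theory without any regularization. For $d\le3$ the roughness of the empirical maps affects only the centering, which permutation removes. For $d\ge4$ small scales dominate the variance. Regularization then has a statistical purpose, since the test of \citet{MLZ} retains power against root-$n$ alternatives.

Some questions remain. For $d\ge4$ we locate the variance only up to logarithmic factors, while its exact order is known for the torus cost \citep{FM,Feng}. We also do not treat unbounded supports, or a positive regularization parameter that tends to zero.

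\appendix

\section{Proofs of the main results}\label{app:A}

\noindent\textbf{Conventions.}
Constants $c,C>0$ depend only on $\rho,\rP,\lambda$, and $n$ is large. We write
\[
a\lesssim b\quad\text{for}\quad a\le(\log n)^Cb,
\]
whereas $\asymp$ involves constants only. An event is \emph{overwhelming} if its complement has probability $o(n^{-p})$ for every $p$. The norm $\|\cdot\|_2$ is that of $L^2(\Prob)$. Set
\[
\ell_0=n^{-1/d}\log n,\qquad \ell=n^{-1/d}(\log n)^{d+2},\qquad
\gamma=\frac2{d+2},\qquad \tau_z(u)=\frac{\ell}{\ell+|u-z|}.
\]
Thus $1\le n\ell^d\lesssim1$.

Let $p_t(z,u)$ be the symmetric kernel of $e^{tL}$ with respect to $\rho$. For bounded $t$, its derivatives of total order $j\le2$ are at most $Ct^{-(d+j)/2}e^{-c|z-u|^2/t}$ up to the boundary \citep{EI}. (The mixed derivatives follow from symmetry and the semigroup property.) For $t\ge1$, the function $p_t-1$ and its derivatives decay exponentially, by the spectral gap. Define
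\[
\eta_z=p_{\ell^2}(z,\cdot),\qquad G_z=\int_{\ell^2}^\infty\{p_t(z,\cdot)-1\}\,dt,\qquad V_z=A^{-1}\nabla G_z .
\]
Then $V_z$ is tangent to $\partial\Omega$, and
\begin{equation}\label{eq:green}
-\dv V_z=\eta_z-1,\qquad |\nabla^jG_z(u)|\le C(\ell+|u-z|)^{2-d-j}\quad(j=1,2),
\end{equation}
where each derivative may act on $u$ or on $z$. Let $H(z,z')=\int\nabla G_z\cdot\nabla G_{z'}\,d\rho$. This is the kernel of $e^{\ell^2L}\mathcal Ke^{\ell^2L}$, and it is centered in each variable. By \eqref{eq:green}, $H(z,z)\lesssim\ell^{2-d}$, and
\begin{equation}\label{eq:H}
|H(z,z')|\le C(\ell+|z-z'|)^{2-d}\qquad(d\ge3).
\end{equation}

Work under $H_0$. Let $N=n+m$, and let $U_1,\dots,U_N$ be the preimages under $T$ of $X_1,\dots,Y_m$. They are i.i.d.\ with law $\rho$. Put $c_i=1/n$ for $i\le n$ and $c_i=-1/m$ otherwise, and
\[
S=\int|T_{\rP_n}-T_{\rQ_m}|^2d\rho,\qquad H_{ik}=H(U_i,U_k),\qquad \Theta=\sum_{i\ne k}c_ic_kH_{ik}.
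\]
Let $S^{(i)}$ and $S^{(i,k)}$ be the values of $S$ after the indicated observations are deleted. Define remainders by
\begin{align*}
S-S^{(i)}&=2c_i\sum_{l\ne i}c_lH_{il}+\frac{\ell^2}{n}R_i,&
S^{(k)}-S^{(i,k)}&=2c_i\sum_{l\ne i,k}c_lH_{il}+\frac{\ell^2}{n}R_i^{(k)} .
\end{align*}
Then $S-\Theta-\ell^2R_i/n$ does not depend on $U_i$, and $R_i^{(k)}$ does not depend on $U_k$. All these variables are bounded by a power of $n$, so their moments may be estimated on an overwhelming event. The theorems rest on the following result, proved in Appendices~\ref{app:B} and~\ref{app:C}.

\begin{proposition}[Leave-one-out expansion]\label{prop:main}
For every $d\ge2$,
\begin{equation}\label{eq:P1}
\|R_i\|_2\lesssim\ell^{-\gamma}.
\end{equation}
If $d\ge4$, then for $k\ne i$ and $1\le M\le n$,
\begin{align}
\E\bigl[(R_i-R_i^{(k)})^2\mid U_i,U_k\bigr]^{1/2}&\lesssim\tau_{U_i}(U_k)^{d-2+\gamma},\label{eq:P2}\\
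\|(|R_i|-M)_+\|_2&\lesssim M^{-\gamma}.\label{eq:P3}
\end{align}
The same bounds hold in the one-sample case, where $N=n$ and $T_{\rQ_m}$ is replaced by $T$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By the Efron--Stein inequality and \eqref{eq:P1}, $\Var(S-\Theta)\lesssim\ell^{4-2\gamma}/n$. Up to logarithms this is $n^{-5/2}$ for $d=2$ and $n^{-31/15}$ for $d=3$. Hence
\begin{equation}\label{eq:red}
\|\mathcal T_{n,m}-\E\mathcal T_{n,m}-r_{n,m}\Theta\|_2\to0 .
\end{equation}
Since $r_{n,m}\sum c_i^2=1$, every symmetric centered kernel $F$ satisfies
\[
\Bigl\|r_{n,m}\sum_{i\ne k}c_ic_kF(U_i,U_k)\Bigr\|_2^2=\{2+O(1/n)\}\|F\|_{L^2(\rho\otimes\rho)}^2 .
\]
Also $H\to\mathcal K$ in Hilbert--Schmidt norm. This gives the limit of the variance. It also allows us to replace $H$ by a finite sum $\sum_{j\le J}\omega_jf_j\otimes f_j$, with an $L^2$ error that is small for large $J$. The statistic $r_{n,m}\Theta$ then becomes
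\begin{equation}\label{eq:finite}
\sum_{j\le J}\omega_j\Bigl\{\Bigl(\sqrt{r_{n,m}}\sum_ic_if_j(U_i)\Bigr)^2-r_{n,m}\sum_ic_i^2f_j(U_i)^2\Bigr\}.
\end{equation}
The central limit theorem and the law of large numbers finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Write $\sigma^2=\Var(S)$ and $b=\ell^2/n$.

\emph{Step 1: the variance.} By \eqref{eq:H}, $\Var(\Theta)\lesssim n^{-2}\ell^{4-d}\le nb^2$. By \eqref{eq:P3} with $M=1$ and the Efron--Stein inequality, $\Var(S-\Theta)\lesssim nb^2$. Thus $\sigma^2\lesssim nb^2$.

Let $(\varphi_j)_{j\ge1}$ be the orthonormal nonconstant eigenfunctions of $-L$, whose eigenvalues are $\asymp j^{2/d}$. The variables $\varphi_j(U_i)\varphi_j(U_k)$, for $i<k$ and $j\ge1$, are orthonormal. Each is orthogonal to the corresponding $S^{(i)}$, $S^{(k)}$ and $S^{(i,k)}$. So \eqref{eq:P2} gives
\[
\E[S\varphi_j(U_i)\varphi_j(U_k)]=2c_ic_k\langle\varphi_j,(H+F)\varphi_j\rangle,
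\qquad |F(z,z')|\lesssim\ell^\gamma|z-z'|^{2-d-\gamma},
\]
for a kernel $F$ depending on $(i,k)$. Fix a dyadic $r\in[\ell,1]$ and consider the block $r^{-d}\le j<2r^{-d}$. On it, $\langle\varphi_j,H\varphi_j\rangle\ge cr^2$. The part of $F$ on $|z-z'|\le r$ has operator norm $\lesssim\ell^\gamma r^{2-\gamma}$, by the Schur test. The rest has squared Hilbert--Schmidt norm $\lesssim\ell^{2\gamma}r^{4-d-2\gamma}$. Therefore the sum of $\langle\varphi_j,F\varphi_j\rangle^2$ over the block is $\lesssim(\ell/r)^{2\gamma}r^{4-d}$. If $r\ge\ell(\log n)^C$ with $C$ large, the sum of $\langle\varphi_j,(H+F)\varphi_j\rangle^2$ is thus at least $cr^{4-d}$. Bessel's inequality over these blocks and all pairs $i<k$ yields
\begin{equation}\label{eq:var}
\sigma^2\ge cn^{-2}\log n,\qquad nb^2\lesssim\sigma^2\lesssim nb^2 .
\end{equation}
These are the stated variance bounds.

\emph{Step 2: truncation.} Let $M=n^{\gamma/(16d)}$, and let $\bar R_i$ be the projection of $R_i$ onto $[-M,M]$. With $\E_i=\E[\,\cdot\mid U_1,\dots,U_i]$, define martingale differences
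\[
\xi_i=q_i+y_i,\qquad q_i=2c_i\sum_{k<i}c_kH_{ik},\qquad y_i=b(\E_i-\E_{i-1})\bar R_i .
\]
Without truncation their sum would be $S-\E S$. By \eqref{eq:P3},
\[
\Bigl\|S-\E S-\sum_i\xi_i\Bigr\|_2^2\lesssim nb^2M^{-2\gamma},
\]
which is $o(\sigma^2)$. Hence $W=\sum\xi_i^2$ satisfies $\E W\sim\sigma^2$. Bernstein's inequality and \eqref{eq:H} give $\max_i|q_i|\lesssim b$ on an overwhelming event, so $\E\max_i\xi_i^2=o(\sigma^2)$. By the martingale central limit theorem \citep[Theorem~3.2]{HH}, it remains to show that $W/\sigma^2\to1$ in probability. We prove that $\Var(W)=o(\sigma^4)$.

\emph{Step 3: the sum of squares.} Replace $U_k$ by an independent copy $U_k'$, and mark the resulting variables by primes. The terms with $i<k$ do not change. For $i>k$,
\[
|q_i-q_i'|\le v_{ik}:=Cn^{-2}\{(\ell+|U_i-U_k|)^{2-d}+(\ell+|U_i-U'_k|)^{2-d}\}.
\]
On an overwhelming event, every ball of radius $\ell$ contains at most $Cn\ell^d$ of the points $U_i,U_i'$. Comparing sums with integrals, we then have $\sum_iv_{ik}^2\lesssim b^2$, and all row and column sums of $(v_{ik})$ are at most $C/n$. So this matrix has operator norm at most $C/n$, with no logarithmic loss. Expanding the squares,
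\[
|W-W'|\le2\sum_{i>k}v_{ik}|\xi_i|+(\log n)^C\Bigl(M^2b^2+Mb\sum_{i>k}|y_i-y_i'|\Bigr).
\]
To bound the last sum, take $r=\ell n^{1/(4d)}$ and use
\[
|\bar R_i-\bar R_i^{(k)}|\le2M\mathbf 1\{|U_i-U_k|\le r\}+|R_i-R_i^{(k)}|\mathbf 1\{|U_i-U_k|>r\},
\]
together with the same inequality for $U_k'$. The sum over $i>k$ of the first indicators has $L^2$ norm at most $Cnr^d$, also after $\E_i$ or $\E_{i-1}$ is applied to each. By \eqref{eq:P2}, each second term has $L^2$ norm $\lesssim\ell^{d/2}(\ell/r)^\gamma$. Consequently
\[
\Bigl\|\sum_{i>k}|y_i-y_i'|\Bigr\|_2\lesssim bMn^{1/2-\gamma/(4d)} .
\]
The Efron--Stein inequality now gives
\[
\Var(W)\le Cn^{-2}\E W+(\log n)^CM^4n^{2-\gamma/(2d)}b^4 .
\]
Both terms are $o(\sigma^4)$ by \eqref{eq:var}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gof}]
The two preceding proofs apply with $N=n$, $c_i=1/n$ and $n$ in place of $r_{n,m}$. If $\rho=\rP$, then $T$ is the identity, $S=W_2^2(\rP_n,\rP)$ and $\mathcal K=G$.
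\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Under the null, the log-likelihood ratio of \eqref{eq:local} is $\Lambda-\frac12\Var(\Lambda)+o_{\Prob}(1)$, where $\Lambda=r_{n,m}^{-1/2}\{\sum h_1(X_i)+\sum h_2(Y_i)\}$. The likelihood ratios are bounded in $L^2$. For $d\le3$, the approximations \eqref{eq:red} and \eqref{eq:finite} therefore remain valid in probability under \eqref{eq:local}. The $j$th linear statistic in \eqref{eq:finite} now has mean $\theta_j$, which proves the first claim.

In the second case, exchanging the samples preserves $S$ and changes the sign of $\Lambda$. So the two are uncorrelated under the null. For fixed $a\in\R$, replacing $S$ by $S+a\sigma\Lambda$ adds to $R_i$ a function of $U_i$ of size $\lesssim1$. This preserves \eqref{eq:P2}, \eqref{eq:P3} and \eqref{eq:var}, so Steps 2 and 3 above apply. Thus $(S-\E S)/\sigma$ and $\Lambda$ are asymptotically jointly normal and independent. Le Cam's third lemma concludes.
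\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perm}]
Let $\pi,\pi'$ be independent uniform permutations. Under the null, \eqref{eq:red} and \eqref{eq:finite} apply to both relabeled statistics. As $\sum c_i=0$, we have $r_{n,m}\sum_ic_{\pi(i)}c_{\pi'(i)}\to0$ in probability. Hence the two centered statistics converge jointly to independent copies of $\mathcal W_0$. By Hoeffding's criterion \citep[Theorem~15.2.3]{LR}, the permutation distribution, shifted by $\E_0\mathcal T_{n,m}$, converges in probability to the law of $\mathcal W_0$. That law is continuous and its support is an interval, so the shifted quantile converges to $c_\alpha$. By contiguity this also holds under \eqref{eq:local}, and Corollary~\ref{cor:local} gives the limiting power.

Finally, $\Prob\{(Z_k+\theta_k)^2\le t\}<\Prob(Z_k^2\le t)$ for all $t>0$ if $\theta_k\ne0$. If $h_1\ne h_2$, there is such a $k$. Shifting this coordinate strictly increases the rejection probability, and shifting the others cannot decrease it.
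\end{proof}

\section{Linearized representation of the empirical map}\label{app:B}

This appendix is deterministic. Functions on $\Omega$ are extended by zero. Let $K(v)=(\ell+|v|)^{-d}$ for $|v|\le2\operatorname{diam}\Omega$, and $K(v)=0$ otherwise. Splitting the integral according to the nearer singularity gives, on $\Omega$,
\begin{equation}\label{eq:conv}
\int K\lesssim1,\qquad K*\tau_y^{d-1}\lesssim\tau_y^{d-1},\qquad
\int_{\partial\Omega}\frac{\tau_y(u)^{d-1}\,du}{(\ell+|u-z|)^{d-1}}\lesssim\tau_y(z)^{d-1}.
\end{equation}

Let $\mu=\sum\mu_j\delta_{x_j}$ with $x_j=T(u_j)$. Call a site \emph{light} if $\mu_j<1/N$, and \emph{heavy} otherwise. Call $\mu$ \emph{regular} if it has at most two light sites and $W_\infty(\mu,\rP)\le\ell_0$. The last condition means that some coupling moves no mass farther than $\ell_0$.

Write $e=T_\mu-T=\nabla w$, where $w=\phi_\mu-\phi$ is normalized by $\int w\,d\rho=0$. Let $\tilde G_z=G_z\circ T^{-1}$, so that $\nabla\tilde G_z(T(u))=V_z(u)$. By \eqref{eq:green}, $\int w\eta_z\,d\rho=\int e\cdot V_z\,d\rho$. Hence $w=w^\lin+w^\rem$, with
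\begin{equation}\label{eq:split}
\begin{aligned}
w^\lin(z)&=\int\tilde G_z\,d\mu=\sum_j\mu_jG_{u_j}(z),\\
w^\rem(z)&=\int\{w(z)-w\}\eta_z\,d\rho-\int\{\tilde G_z(T_\mu)-\tilde G_z(T)-V_z\cdot e\}\,d\rho .
\end{aligned}
\end{equation}

\begin{lemma}[Size of the cells]\label{lem:size}
If $\mu$ is regular, then $\Omega_j\subset B(u_j,\ell)$ for all $j$, and $|e|\le\ell$. Moreover, $|\nabla w^\lin|\lesssim\ell$ and $|w^\rem|\lesssim\ell^2$.
\end{lemma}

\begin{proof}
Let $a=\max_j\max_{u\in\Omega_j}|u-u_j|\asymp\|e\|_\infty$. In bounding $a$ we may assume $a\ge\ell_0$. Put $R=C_1a\log n$ with $C_1$ large, and
\[
\bar e=\sup_{z\in\R^d}R^{-d/2}\|e\|_{L^2(B(z,R))}.
\]
Choose $U\sim\rho$ and $X'\sim\mu$ with $|X'-T(U)|\le\ell_0$.

Use \eqref{eq:green} and \eqref{eq:split} with $a$ in place of $\ell$. Since $w^\lin(z)=\E[\tilde G_z(X')-\tilde G_z(T(U))]$, we have $|\nabla w^\lin|\le C\ell_0\log n$. In the first term of $w^\rem$ write $w(z+v)-w(z)=\int_0^1v\cdot e(z+sv)\,ds$. In the second use Taylor's formula on the convex set $\mathcal X$, and $|e|^2\le Ca|e|$. This bounds $|w^\rem|$ by the convolution of $|e|$ with a measure of mass $Ca\log n$. So for every $z$ there is a constant $\bar w$ with
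\begin{equation}\label{eq:wosc}
R^{-d/2}\|w-\bar w\|_{L^2(\Omega\cap B(z,4R))}\le C(R\ell_0+a\bar e)\log n .
\end{equation}

Let $\phi^*$ be the convex conjugate of $\phi$. Put $D(u,x_j)=\phi(u)+\phi^*(x_j)-u\cdot x_j\asymp|u-u_j|^2$ and $g(x_j)=\phi^*(x_j)-\psi_j$. Then $g(x_j)\le w(u)+D(u,x_j)$, with equality on $\Omega_j$. Let $\vartheta:\mathcal X\to[0,1]$ be $C/R$-Lipschitz, with $\vartheta\circ T$ equal to $1$ on $B(z,2R)$ and to $0$ outside $B(z,3R)$. The function $\vartheta(g-\bar w)$ has the same mean at $X=T_\mu(U)$ and at $X'$. Therefore
\[
\E[\vartheta(X)D(U,X)]\le\E[\{\vartheta(X')-\vartheta(X)\}\{w(U)-\bar w\}]+\E[\vartheta(X')D(U,X')].
\]
By the Cauchy--Schwarz inequality and \eqref{eq:wosc},
\[
\bar e^2\le C(\bar e+\ell_0)(\ell_0\log n+\bar e/C_1)+C\ell_0^2 .
\]
For large $C_1$ this gives $\bar e\le C\ell_0\log n$.

Now let $u^*\in\Omega_j$ satisfy $|u^*-u_j|=a$. Monotonicity of $T_\mu$ gives $e(u)\cdot(u-u^*)\ge(x_j-T(u))\cdot(u-u^*)$. The right side is at least $ca^2$ at the midpoint of $u^*$ and $u_j$, and hence in a ball of radius $c'a$ around it. Thus $|e|\ge ca$ on the intersection of that ball with $\Omega$, and $a^{d+2}\le CR^d\bar e^2$. It follows that $a\le C\ell_0(\log n)^{1+d/2}=o(\ell)$. The last two claims follow by repeating the bounds on \eqref{eq:split} at scale $\ell$.
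\end{proof}

\noindent\textbf{Calculus on the cells.}
Call two sites \emph{close} if $|u_j-u_l|\le C\ell$, for a fixed constant that may be taken as large as needed. For a regular measure, a ball of radius $C\ell$ meets $\lesssim1$ cells. Each of them has perimeter at most $C\ell^{d-1}$, by convexity. For the faces $F_{jl}=\Omega_j\cap\Omega_l$ define the measures
\[
\alpha_{jl}=\frac{\rho\;\mathrm{area}|_{F_{jl}}}{|x_j-x_l|},\qquad
\nu=\rho+\ell\sum_{j<l}\mathrm{area}|_{F_{jl}} .
\]
Then $\nu(B(u,\ell))\lesssim\ell^d$. Let $a_{jl}$ be the mass of $\alpha_{jl}$, and let $(\mathcal Lf)_j=\sum_la_{jl}(f_j-f_l)$. This is the Laplacian of a connected graph. Write $\hat f$ for the function equal to $f_j$ on $\Omega_j$. From now on, $Dg$ denotes $\rho$ times the distributional derivative of $g$ in the interior of $\Omega$. Thus $DT_\mu=\sum_{j<l}(x_j-x_l)^{\otimes2}\alpha_{jl}$ and $|De|\le C\nu$.

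If distinct sites and positive masses vary in a $C^1$ way, then so does $\psi$, modulo constants \citep{KMT,GKL}. With $\dot\phi_j(u)=u\cdot\dot x_j-\dot\psi_j$,
\begin{equation}\label{eq:diff}
\dot\mu_j=\sum_l\int(\dot\phi_j-\dot\phi_l)\,d\alpha_{jl},\qquad \rho\,\dot T_\mu=D\dot\phi_\mu .
\end{equation}
The second identity is understood after integration in time. It is then an equality of measures, so it may be tested against any bounded Borel field.

For smooth functions $g_j$ and a smooth field $V$ tangent to $\partial\Omega$, the divergence theorem gives
\begin{equation}\label{eq:gauss}
\sum_{j<l}\int(g_j-g_l)\,V\cdot(x_j-x_l)\,d\alpha_{jl}=-\sum_j\int_{\Omega_j}\dv(g_jV)\,d\rho .
\end{equation}
Let $\epsilon_{jl}(u)=V_z(u)\cdot(x_j-x_l)-G_z(u_j)+G_z(u_l)$. For close sites and $|u-u_j|\le C\ell$, Taylor's formula for $\tilde G_z$ gives
\begin{equation}\label{eq:eps}
|\epsilon_{jl}(u)|+\ell|\nabla\epsilon_{jl}(u)|\le C\ell|x_j-x_l|K(u-z).
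\end{equation}
Taking $g_j=f_j$ and $V=V_z$ in \eqref{eq:gauss}, we obtain
\begin{equation}\label{eq:key}
\int\hat f(\eta_z-1)\,d\rho=\sum_j(\mathcal Lf)_jG_z(u_j)+\sum_{j<l}\int(f_j-f_l)\epsilon_{jl}\,d\alpha_{jl}.
\end{equation}

\begin{lemma}[Lipschitz estimate for the cell Laplacian]\label{lem:lip}
Let $\mu$ be regular and $(\mathcal Lf)_j=\sum_lJ_{jl}$, where $J$ is antisymmetric and supported on close pairs. For $u\in\Omega$ put $|J|(u)=\ell^{-d}\sum_{j:|u_j-u|\le\ell}\sum_l|J_{jl}|$.
\begin{enumerate}
\item[(a)] For close heavy sites, $|f_j-f_l|\lesssim\ell^2(K*|J|)(u_j)$.
\item[(b)] If instead $j$ is light and has no light neighbor, the same bound holds with the additional term $\ell\mu_j^{1/d-1}|(\mathcal Lf)_j|$.
\item[(c)] If there is at most one light site and $|J_{jl}|\le Ma_{jl}|x_j-x_l|$, then $|f_j-f_l|\lesssim M\ell$ for all close sites.
\end{enumerate}
\end{lemma}

\begin{proof}
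(a) Redefine $f$ at the light sites so that $\mathcal Lf$ vanishes there. By the symmetry of $\mathcal L$ and the maximum principle, this replaces a unit source at a light site by a probability distribution on heavy sites within distance $4\ell$. By linearity it thus suffices to treat $\mathcal Lf=\mathbf 1_{\{1\}}-\mathbf 1_{\{2\}}$ for two close heavy sites, and to show that $|f_j-f_l|\lesssim\ell^2K(u_j-u_1)$.

Let $\mathcal E=\sum_{j<l}(f_j-f_l)^2\alpha_{jl}$, and put $g(z)^2=\ell^{-d}\mathcal E(B(z,C_0\ell))$ for $z\in\R^d$, with $C_0$ large. The measure $\sum|x_j-x_l|^2\alpha_{jl}$ is at most $C\nu$. So the Cauchy--Schwarz inequality gives $|D\hat f|(B(z,C_0\ell))\lesssim\ell^dg(z)$. Apply the $L^1$ Poincar\'e inequality on the convex set $\Omega\cap B(z,C_0\ell)$. Heavy cells have mass at least $1/N$, and the values at light sites are averages of nearby heavy values. Hence
\begin{equation}\label{eq:osc}
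|f_j-f_l|\lesssim\ell g(z)\qquad\text{whenever }u_j,u_l\in B(z,C\ell).
\end{equation}
In particular, $\mathcal E(\Omega)=f_1-f_2\lesssim\ell^{1-d/2}\mathcal E(\Omega)^{1/2}$, so $\mathcal E(\Omega)\lesssim\ell^{2-d}$.

Chaining \eqref{eq:osc} along segments and using the Gaussian decay of $\eta_u$, we get $|\hat f(u)-\int\hat f\eta_u\,d\rho|\lesssim\ell(K*g)(u)$. By \eqref{eq:eps}, the last term of \eqref{eq:key} at $z=u$ obeys the same bound. Therefore
\begin{equation}\label{eq:rep}
\Bigl|\hat f(u)-\int\hat f\,d\rho-\{G_u(u_1)-G_u(u_2)\}\Bigr|\lesssim\ell(K*g)(u).
\end{equation}
The gradient of the term in braces is at most $C\ell K(u-u_1)$.

For $R\ge C_0\ell$ define
\[
g_R(z)=R^{-d/2}\|g\|_{L^2(B(z,R))},\qquad \varpi(z)=(R+|z-u_1|)^{-d},\qquad M_R=\sup_{\R^d}g_R/\varpi<\infty .
\]
We have $K*\varpi\lesssim\varpi$, uniformly in $R$. If $|z-u_1|\le10R$, the bound on $\mathcal E(\Omega)$ gives $g_R(z)\lesssim\ell(R/\ell)^{d/2}\varpi(z)$. Otherwise, let $\vartheta$ be a $1/R$-Lipschitz cutoff equal to $1$ on $B(z,3R)$ and to $0$ outside $B(z,4R)$, and put $\vartheta_j=\vartheta(u_j)$. For any constant $\bar f$, testing the equation with $\vartheta_j^2(f_j-\bar f)$ gives Caccioppoli's inequality
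\[
\mathcal E(B(z,2R))\le C\sum_{j,l}a_{jl}(\vartheta_j-\vartheta_l)^2(f_j-\bar f)^2 .
\]
Insert $|\vartheta_j-\vartheta_l|\le C|x_j-x_l|/R$ and \eqref{eq:rep}, and then use Minkowski's inequality. This gives
\[
g_R(z)\lesssim\ell\varpi(z)+\frac\ell R\,R^{-d/2}\|K*g\|_{L^2(B(z,6R))}\lesssim\Bigl(\ell+\frac\ell RM_R\Bigr)\varpi(z).
\]
Altogether, $M_R\le(\log n)^{C_2}\{\ell(R/\ell)^{d/2}+(\ell/R)M_R\}$, with $C_2$ independent of $R$. The choice $R=2\ell(\log n)^{C_2}$ yields $M_R\lesssim\ell$. Averaging \eqref{eq:osc} over $z\in B(u_j,\ell)$ proves (a).

(b), (c) The value $f_j$ is an average of the neighboring values plus $(\mathcal Lf)_j/\sum_la_{jl}$. The relative isoperimetric inequality in $\Omega$ gives $\sum_la_{jl}\ge c\mu_j^{1-1/d}/\ell$, which proves (b). In (c), $|J|\lesssim M/\ell$, and the quotient is at most $CM\ell$.
\end{proof}

\begin{lemma}[Deleting a site]\label{lem:del}
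Let $\mu=(1-b)\mu'+b\delta_{T(y)}$ with $b\le C/n$, and let $\Delta$ denote the change from $\mu'$ to $\mu$. Suppose that all measures on the segment between them are regular, with at most one light site other than $T(y)$. Then
\begin{equation}\label{eq:dpsi}
|\Delta\psi_j-\Delta\psi_l|\lesssim\ell^2\tau_y(u_j)^{d-1}
\end{equation}
for close sites with $|u_j-y|,|u_l-y|>2\ell$. Moreover, for all $u\in\Omega$,
\begin{equation}\label{eq:dT}
\ell^{-d}\int_{B(u,\ell)}|\Delta T_\mu|\,d\rho\lesssim\ell\tau_y(u)^{d-1},\qquad
|\Delta w^\rem(u)|\lesssim\ell^2\tau_y(u)^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Along the segment $(\mu^s)_{0<s\le1}$, \eqref{eq:diff} gives $-\mathcal L\dot\psi=b(1-sb)^{-1}(\delta_{T(y)}-\mu^s)$. Let $\bar\eta_j=\int_{\Omega_j}\eta_y\,d\rho$. By \eqref{eq:gauss},
\[
\bar\eta_j-\mu^s_j=\sum_l\int V_y\cdot(x_j-x_l)\,d\alpha_{jl}.
\]
Write $\delta_{T(y)}-\bar\eta$ as a flux as well, by sending the mass $\bar\eta_j$ through a chain of close sites along the segment from $y$ to $u_j$. By \eqref{eq:green} and the Gaussian decay of $\eta_y$, the total flux, including the factor $b$, satisfies $|J|\lesssim\tau_y^{d-1}$. Apply Lemma~\ref{lem:lip}(a),(b) and \eqref{eq:conv}. The extra term in (b) is at most $C\ell^2/n$ and is negligible. Integration in $s$ proves \eqref{eq:dpsi}, because the normalized potentials are continuous at $s=0$.

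A point $u$ that passes from cell $j$ to cell $l$ lies in the slab
\begin{equation}\label{eq:slab}
|u\cdot(x_j-x_l)-\psi_j+\psi_l|\le|\Delta\psi_j-\Delta\psi_l| .
\end{equation}
At such a point $|\Delta T_\mu|=|x_j-x_l|$, and $-\Delta w$ lies between $\Delta\psi_j$ and $\Delta\psi_l$. This gives the first bound in \eqref{eq:dT}. It also shows that $\Delta w$ oscillates by $\lesssim\ell^2\tau_y(u)^{d-1}$ on $B(u,\ell)$. Within distance $C\ell$ of $y$, both statements follow from $|e|\le\ell$. The oscillation bound controls the change of the first term of $w^\rem$ in \eqref{eq:split}. The second term changes by at most $C\ell K*|\Delta T_\mu|$, and \eqref{eq:conv} concludes.
\end{proof}

Now take two regular measures $\mu_X,\mu_Y$ such that no face of one is parallel to a face of the other. Subscripts $X,Y$ mark their maps and potentials, and unmarked sites and faces belong to $\mu_X$. The jump sets of $e_X$ and $e_Y$ meet in a set of zero area. So the product rule gives, for smooth $V$ tangent to $\partial\Omega$,
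\begin{equation}\label{eq:prod}
\int e_X\cdot(De_Y)V+\int e_Y\cdot(De_X)V=-\int e_X\cdot e_Y\,\dv V\,d\rho .
\end{equation}
Put $\beta_{jl}=|x_j-T_Y|^2-|x_l-T_Y|^2$, and let $\chi$ solve the adjoint equation
\[
(\mathcal L\chi)_j=\sum_l\int\beta_{jl}\,d\alpha_{jl}.
\]

\begin{lemma}[Adjoint representation]\label{lem:adj}
Let $x_0=T(z)$ be a site of $\mu_X$, and let all its other sites be heavy. Then $|\chi_j-\chi_l|\lesssim\ell^2$ for close sites. The derivative of $\int|T_X-T_Y|^2d\rho$ in the direction $\dot\mu_X=\delta_{x_0}-\mu_X$, in the sense of \eqref{eq:diff}, is
\[
2\int\nabla(w_X^\lin-w_Y^\lin)\cdot\nabla G_z\,d\rho+2I+\Pi,\qquad I=\int e_X\cdot(De_Y)V_z .
\]
Here $\Pi=\Pi_1+\dots+\Pi_4$ satisfies $|\Pi|\lesssim\ell^2$, and
\begin{align*}
\Pi_1&=\int(\chi_0-\hat\chi)\eta_z\,d\rho,&
\Pi_2&=\sum_{j<l}\int(\chi_j-\chi_l-\beta_{jl})\epsilon_{jl}\,d\alpha_{jl},\\
\Pi_3&=\int(|e_X|^2-2e_X\cdot e_Y)(\eta_z-1)\,d\rho,&
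\Pi_4&=2\int\nabla(w_X^\rem-w_Y^\rem)\cdot\nabla G_z\,d\rho .
\end{align*}
\end{lemma}

\begin{proof}
On $F_{jl}$ we have $|\beta_{jl}|\le4\ell|x_j-x_l|$, so Lemma~\ref{lem:lip}(c) gives the first claim. Up to a constant, the functional is $\sum\mu_j|x_j|^2-2\int T_X\cdot T_Y\,d\rho$. With $f=-\dot\psi$, \eqref{eq:diff} shows that its derivative is
\[
\sum_{j<l}(f_j-f_l)\int\beta_{jl}\,d\alpha_{jl}=\sum_jf_j(\mathcal L\chi)_j=\sum_j\chi_j\dot\mu_j=\Pi_1+\int\hat\chi(\eta_z-1)\,d\rho .
\]
By \eqref{eq:key} and the adjoint equation, the last integral equals $\Pi_2+\sum_{j<l}\int\beta_{jl}V_z\cdot(x_j-x_l)\,d\alpha_{jl}$. Write $\beta_{jl}=|x_j-T|^2-|x_l-T|^2-2e_Y\cdot(x_j-x_l)$, and apply \eqref{eq:gauss} with $g_j=|x_j-T|^2$. The sum becomes
\[
2\int e_X\cdot\nabla G_z\,d\rho+\int|e_X|^2(\eta_z-1)\,d\rho-2\int e_Y\cdot(DT_X)V_z .
\]
Now $DT_X=A\rho+De_X$, \eqref{eq:prod} and \eqref{eq:split} give the formula.

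The bounds on $\Pi_1,\Pi_2,\Pi_3$ follow from the first claim, \eqref{eq:eps} and $|e|\le\ell$. For $\Pi_4$, use Lemma~\ref{lem:size} and the following consequence of integration by parts:
\begin{equation}\label{eq:ibp}
\Bigl|\int\nabla g\cdot\nabla G_z\,d\rho\Bigr|\le C(K*|g|)(z)+C\int_{\partial\Omega}\frac{|g(u)|\,du}{(\ell+|u-z|)^{d-1}} .\qedhere
\end{equation}
\end{proof}

\section{Proof of the leave-one-out expansion}\label{app:C}

We condition on at most two observations, give them weights in $[0,1]$ and all others weight one, and normalize within each sample. All the resulting measures are regular on an overwhelming event, uniformly in the conditioned positions and weights. To see this, recall that for every $p$ the $W_\infty$-distance from $\rP$ to the empirical measure of $n$ observations is at most $C_p\,n^{-1/d}(\log n)^{3/4}$ with probability $1-O(n^{-p})$ \citep[Theorem~1.1]{GTS}. It remains to note that
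\[
W_\infty((1-b)\rP+b\delta_x,\rP)\le Cb^{1/d}.
\]
For the uniform law on $\mathcal X$, let $g$ be the gauge of $\mathcal X$ centered at $x$, and move points radially so that $g^d$ becomes $(g^d-b)_+/(1-b)$. The general case follows because $\rP$ is the image of the uniform law under a diffeomorphism of $\mathcal X$.

The non-parallelism needed in \eqref{eq:prod} holds almost surely. Off the overwhelming event the total variation of $De$ is still at most $Cn$. We omit additive errors that are smaller than every power of $1/n$.

The first lemma provides the cancellation in $I$. The identity \eqref{eq:comm} in its proof is an analogue of the isometry formula for the Skorokhod integral.

\begin{lemma}[Averaging by commuting flows]\label{lem:avg}
Let $\mu$ be the measure of one sample, in which either no observation is conditioned, or one is fixed at $T(z)$ with a given weight. Let $\Xi$ be a random Borel matrix field, independent of this sample and bounded by a power of $n$. Put
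\[
\mathfrak m(u)=\Bigl\|\ell^{-d}\int_{B(u,\ell)}|\Xi|\,d\nu\Bigr\|_2,\qquad
\mathcal M_s=\int_\Omega\Bigl\{\frac\ell s+\tau_z(u)+\frac{\ell}{\ell+\operatorname{dist}(u,\partial\Omega)}\Bigr\}\mathfrak m(u)\,du .
\]
Then, for $\ell\le s\le C$,
\[
\Bigl|\E\int\Xi:De\Bigr|\lesssim\mathcal M_s,\qquad
\Bigl\|\int\Xi:De\Bigr\|_2\lesssim\mathcal M_s+s^{d/2}\|\mathfrak m\|_{L^2(\Omega)} .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the cells follow an incompressible flow.} Let $V$ be smooth and compactly supported in $\operatorname{int}\Omega\setminus\{z\}$. Assume $\dv V=0$, $|V|\le C$ and $|\nabla V|\le C/s'$, where $s'\le C$. Move the points by $\dot u_j=V(u_j)$, so that $\dot x_j=A(u_j)V(u_j)$. This preserves the law of the sample. Put
\[
q(u,u')=(u-u')\cdot A(u')V(u')+V(u)\cdot\{T(u')-T(u)\}.
\]
Both gradients of $q$ are at most $C\ell/s'$ when $|u-u'|\le C\ell$. On $\Omega_j$ we have
\[
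\dot\phi_\mu=-V\cdot e+q(\cdot,u_j)+\zeta_j,\qquad\zeta_j=u_j\cdot\dot x_j-\dot\psi_j .
\]
The masses are constant, and $V$ has zero flux out of each cell. So \eqref{eq:diff} gives
\[
(\mathcal L\zeta)_j=-\sum_l\int\{q(\cdot,u_j)-q(\cdot,u_l)\}\,d\alpha_{jl}.
\]
If $\mu$ is regular, Lemma~\ref{lem:lip}(c) gives $|\zeta_j-\zeta_l|\lesssim\ell^2/s'$ for close sites. Hence, as measures,
\begin{equation}\label{eq:flow}
|\rho\,\dot T_\mu+(De)V|\lesssim(\ell/s')\,\nu .
\end{equation}

\emph{Step 2: localization.} Take a Whitney partition of $\operatorname{int}\Omega\setminus\{z\}$ into cubes $\square$, refined so that the side $s_\square$ is comparable to the minimum of $s$ and the distance to $\partial\Omega\cup\{z\}$. We can arrange that the doubled cubes lie in this open set and that each meets boundedly many others. The cubes with $s_\square<C\ell$ contribute at most $C\mathcal M_s$ in $L^2$, since $|De|\le C\nu$. Divide the others into boundedly many classes with disjoint doubled cubes. It suffices to treat one class and one column $\Xi_1$ of $\Xi$, corresponding to the coordinate vector $\mathbf e_1$.

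For each cube let $V_\square=\rho^{-1}(\partial_2g\,\mathbf e_1-\partial_1g\,\mathbf e_2)$. Here $g$ is the second coordinate, measured from the center of $\square$, times a smooth cutoff equal to $1$ near $\square$ and supported in $2\square$. This field satisfies the conditions of Step 1 with $s'=s_\square$, and equals $\mathbf e_1/\rho$ on $\square$. Let $\mathcal A_\square$ denote differentiation along its flow, and put
\[
F_\square=\int_\square\rho\,\Xi_1\cdot e\,d\rho,\qquad N_\square=\int_\square|\Xi|\,d\nu .
\]
Multiply $F_\square$ by a Lipschitz function of $W_\infty(\mu,\rP)/\ell_0$ that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. By \eqref{eq:flow}, it is then Lipschitz along each flow, with a constant polynomial in $n$. So it lies in the $L^2$ domain of each generator, and its derivatives are unchanged on an overwhelming event. On that event, for $\square'\ne\square$,
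\begin{equation}\label{eq:AF}
\Bigl|\mathcal A_\square F_\square+\int_\square\Xi_1\cdot(De)\mathbf e_1\Bigr|\lesssim\frac{\ell}{s_\square}N_\square,\qquad
|\mathcal A_{\square'}F_\square|\lesssim\frac\ell{s_{\square'}}N_\square .
\end{equation}

\emph{Step 3: orthogonality.} Invariance of the law gives $\E\mathcal A_\square F_\square=0$. Two flows with disjoint supports induce commuting unitary operators $O,O'$ on $L^2(\Prob)$. For these,
\[
\langle(O-1)F,(O'-1)F'\rangle=\langle(O'^{-1}-1)F,(O^{-1}-1)F'\rangle .
\]
Dividing by the flow times and letting them tend to zero,
\begin{equation}\label{eq:comm}
\E[\mathcal A_\square F_\square\;\mathcal A_{\square'}F_{\square'}]=\E[\mathcal A_{\square'}F_\square\;\mathcal A_\square F_{\square'}].
\end{equation}
With \eqref{eq:AF} this yields
\[
\Bigl\|\sum_\square\mathcal A_\square F_\square\Bigr\|_2^2\lesssim\sum_\square\|N_\square\|_2^2+\Bigl(\sum_\square\frac\ell{s_\square}\|N_\square\|_2\Bigr)^2 .
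\]
Since $\|N_\square\|_2\le C\int_{2\square}\mathfrak m$, the first sum is at most $Cs^d\|\mathfrak m\|_{L^2}^2$, and the sum in parentheses is at most $C\mathcal M_s$. Both claims now follow from the first bound in \eqref{eq:AF}.
\end{proof}

Faces can be small or nearly parallel, so their stability holds only in mean square. Condition on $U_i=z$ and $U_k=y$, where $i\le n$, and give observation $i$ a weight $t\in(0,1]$. Let $\Delta$ be the change caused by including observation $k$, and $\Delta T$ the change in the map of the sample that contains it.

\begin{lemma}[Stability of the faces]\label{lem:face}
Let $d\ge4$. On an overwhelming event there is a random function $\kappa$ with the following properties for a.e.\ $u\in\Omega$.
\begin{enumerate}
\item[(a)] Its conditional norm on that event satisfies $\|\kappa(u)\|_2\lesssim1$, unless both $y$ and $z$ lie in $B(u,C\ell)$.
\item[(b)] If $\nu$ belongs to the sample that does not contain $k$, then
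\[
\ell^{-1}\int_{B(u,\ell)}|\Delta T|\,d\nu+\rho(B(u,\ell)\cap\{\Delta T\ne0\})\lesssim\ell^d\kappa(u)\tau_y(u)^{d-1}.
\]
\item[(c)] If $|u_j-u|\le\ell$ and $|\varphi|+\ell|\nabla\varphi|\le1$ on $\Omega\cap B(u,2\ell)$, then
\[
\Bigl|\Delta\int\varphi\,d\alpha_{jl}\Bigr|+\ell^{-2}\Bigl|\Delta\int\varphi\beta_{jl}\,d\alpha_{jl}\Bigr|\lesssim\ell^{d-2}\kappa(u)\tau_y(u)^{d-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Omega=\{\Phi\le1\}$, where $\Phi$ is the squared gauge about an interior point. It is uniformly convex with Lipschitz gradient. Let $v,v'$ range over the segments that join two observations of the same sample whose preimages lie in $B(u,C\ell)$. Define
\[
\kappa(u)=\sum_v\frac{\ell^2}{|v|^2}\Bigl\{\frac1{\sin\angle(v,\nabla\Phi(u))}+\sum_{v'\ne v}\frac1{\sin\angle(v,v')}\Bigr\}.
\]

(a) On an overwhelming event there are $\lesssim1$ terms, and every segment with an unconditioned endpoint has length at least $\exp(-\log^2n)$. So it suffices to bound the expected sum of the squared terms. Two distinct segments contain no cycle, and at most one of their endpoints is conditioned. We may therefore use the vectors $v,v'$ as separate integration variables. After rescaling by $\ell$, each free endpoint contributes a factor $Cn\ell^d\lesssim1$. The function $\sin^{-2}$ is integrable on the sphere because $d\ge4$. The integral of $|v|^{-4}$ is bounded for $d\ge5$ and is $O(\log^2n)$ for $d=4$.

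If $|u-y|\le C\ell$, then (b) and (c) follow from $|\Delta T|\le2\ell$ and $a_{jl}\le C\ell^{d-1}/|x_j-x_l|$. Suppose that $u$ is farther from $y$. By \eqref{eq:dpsi}, the offsets $\psi_j-\psi_l$ of the nearby faces of both samples change by at most some $\delta\lesssim\ell^2\tau_y(u)^{d-1}$. Inside a ball of radius $C\ell$, a slab of width $a$ with normal $v$ has volume at most $C\ell^{d-1}a$. It meets a hyperplane with normal $v'$ in area at most $C\ell^{d-2}a/\sin\angle(v,v')$. Applied to the slabs \eqref{eq:slab}, which have width at most $2\delta/|v|$, this proves (b).

(c) Let $v=x_j-x_l$. The hyperplane of $F_{jl}$ moves by a normal translation of length $\varsigma\le\delta/|v|$. If $\varsigma>\ell$, the bound $a_{jl}\le C\ell^{d-1}/|v|$ suffices, so assume $\varsigma\le\ell$. Split $F_{jl}$ according to the cells of the second sample, on each of which $\beta_{jl}$ is a constant of size at most $C\ell^2$. Each piece is cut out of the hyperplane by $\Omega$ and by half-spaces whose normals are segments $v'\ne v$. Compare the two versions of a piece after undoing the translation. Each half-space contributes to their symmetric difference an area at most
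\[
C\ell^{d-2}(\delta/|v'|+\varsigma)/\sin\angle(v,v').
\]

The constraint $\Omega$ contributes only points of the hyperplane in $B(u,C\ell)$ at which $|\Phi-1|\le C\varsigma$. If there are such points, then $|\nabla\Phi(u)|\ge c$. Let $p$ minimize $\Phi$ on the hyperplane, and put $R=\ell+|u-p|$. Since $\nabla\Phi(p)$ is parallel to $v$, we have $\sin\angle(v,\nabla\Phi(u))\le CR$. Use polar coordinates about $p$ in the hyperplane, with radius $s$. The ball subtends a solid angle at most $C(\ell/R)^{d-2}$, and $s\le CR$ on it. Along each ray $\partial_s\Phi\ge cs$, so $\int s\,ds\le C\varsigma$ over the points in question. Their area is thus at most
\[
C(\ell/R)^{d-2}R^{d-3}\varsigma\le C\ell^{d-2}\varsigma/\sin\angle(v,\nabla\Phi(u)).
\]
On the common part of the two pieces, the translation changes $\varphi\rho$ by at most $C\varsigma/\ell$. Adding these contributions and dividing by $|v|$ proves (c).
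\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By symmetry between the samples we may take $i\le n$. Condition on $U_i=z$.

\emph{Step 1: representation.} Give observation $i$ the weight $t$. Then $\dot\mu_X=(\delta_{T(z)}-\mu_X)/(n-1+t)$. Integrate Lemma~\ref{lem:adj} over $t\in(0,1]$, and note that
\[
\int\nabla w^\lin\cdot\nabla G_z\,d\rho=\sum_j\mu_jH(u_j,z).
\]
All terms in that lemma are $\lesssim\ell$. Replacing the total weights by $n$ and $m$ therefore gives
\begin{equation}\label{eq:R}
\Bigl|\ell^2R_i-\frac{H(z,z)}n-\int_0^1(2I+\Pi)\,dt\Bigr|\lesssim\frac\ell n\le\ell^{d+1}.
\end{equation}
The same formula holds for $R_i^{(k)}$, with observation $k$ deleted. The error is smaller than all the bounds claimed.

By a smooth partition of unity, write $V_z=\sum_rV^r$ over $r=2^j\ell\le C$, $j\ge0$. Here $V^r$ is tangent to $\partial\Omega$, is supported in the shell $\ell+|u-z|\asymp r$, and satisfies $|V^r|+r|\nabla V^r|\le Cr^{1-d}$. Let $I=\sum_rI^r$ be the corresponding decomposition. It has $O(\log n)$ terms, and $|I^r|\lesssim\ell r$.

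\emph{Step 2: proof of \eqref{eq:P1}.} Apply Lemma~\ref{lem:avg} to the second sample with $\Xi=e_X\otimes V^r$. Then $\mathfrak m\lesssim\ell r^{1-d}$ on a slightly larger shell, and $\mathfrak m=0$ elsewhere. For $\ell\le s\le r$ we obtain
\[
|\E I^r|\lesssim\ell r\,\frac\ell s,\qquad\|I^r\|_2\lesssim\ell r\Bigl\{\frac\ell s+\Bigl(\frac sr\Bigr)^{d/2}\Bigr\}.
\]
The choices $s=r$ and $s=\ell(r/\ell)^{1-\gamma}$ give, respectively,
\begin{equation}\label{eq:mean}
|\E I^r|\lesssim\ell^2,\qquad\|I^r\|_2\lesssim\ell^2(r/\ell)^\gamma .
\end{equation}
With \eqref{eq:R} and $|\Pi|\lesssim\ell^2$, this proves \eqref{eq:P1}.

\emph{Step 3: influence of a second observation on $I$.} Let $d\ge4$, condition also on $U_k=y$, and put $\varrho=r+|y-z|$. We claim that
\begin{equation}\label{eq:dI}
\|\Delta I^r\|_2\lesssim\ell^2(r/\ell)^{1-\gamma}(\ell/\varrho)^{d-1}.
\end{equation}
If $k\le n$, then $\Delta I^r=\int\Delta T\cdot(De_Y)V^r$. If $k>n$, then \eqref{eq:prod} gives
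\[
\Delta I^r=-\int\Delta T\cdot(De_X)V^r-\int e_X\cdot\Delta T\,\dv V^r\,d\rho,
\]
and the last term is $\lesssim\ell^2(\ell/\varrho)^{d-1}$ by \eqref{eq:dT}. In both cases apply Lemma~\ref{lem:avg} to the sample that does not contain $k$, with $\Xi=\Delta T\otimes V^r$. Lemma~\ref{lem:face}(a),(b) gives $\mathfrak m\lesssim\ell r^{1-d}\tau_y^{d-1}$ on the shell. (Within distance $C\ell$ of $y$, use $|\Delta T|\le2\ell$ instead.) Consider separately the cases $\varrho\gg r$ and $\varrho\asymp r$, and integrate the boundary weight over the level sets of $\operatorname{dist}(\cdot,\partial\Omega)$, which are convex surfaces. For $\ell\le s\le r$ this gives
\[
\mathcal M_s\lesssim\ell^2\,\frac rs\Bigl(\frac\ell\varrho\Bigr)^{d-1},\qquad
s^{d/2}\|\mathfrak m\|_{L^2}\lesssim\ell^2\Bigl(\frac s\ell\Bigr)^{d/2}\Bigl(\frac\ell\varrho\Bigr)^{d-1}.
\]
Since $\gamma d/2=1-\gamma$, the choice $s=\ell(r/\ell)^\gamma$ proves \eqref{eq:dI}. Summing over $r$,
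\begin{equation}\label{eq:dIsum}
\|\Delta I\|_2\lesssim\ell^2\tau_y(z)^{d-2+\gamma}.
\end{equation}

\emph{Step 4: influence on $\Pi$.} We show that
\begin{equation}\label{eq:dPi}
\|\Delta\Pi\|_2\lesssim t^{1/d-1}\ell^2\tau_y(z)^{d-1}.
\end{equation}
For $|y-z|\le C\ell$ this follows from $|\Pi|\lesssim\ell^2$. Otherwise Lemma~\ref{lem:face}(a) applies at a.e.\ $u$. By \eqref{eq:conv}, the function $\Psi=K*(\kappa\tau_y^{d-1})$ then satisfies $\|\Psi(u)\|_2\lesssim\tau_y(u)^{d-1}$.

Let $\chi'$ be the adjoint solution without observation $k$. If $k\le n$, extend it to the new site by the value at a close heavy site. Subtract the two adjoint equations. With the Laplacian of the full configuration,
\[
(\mathcal L(\chi-\chi'))_j=\sum_lJ_{jl},\qquad J_{jl}=\Delta\int\beta_{jl}\,d\alpha_{jl}-(\chi_j'-\chi_l')\,\Delta a_{jl}.
\]
Lemma~\ref{lem:face}(c) gives $|J|\lesssim\kappa\tau_y^{d-1}$. By Lemma~\ref{lem:lip}(a),(b), the increments of $\chi-\chi'$ between close sites near $u$ are $\lesssim t^{1/d-1}\ell^2\Psi(u)$. The effect of these increments on $\Pi_1+\Pi_2$ is $\lesssim t^{1/d-1}\ell^2\{\Psi+K*\Psi\}(z)$, by the Gaussian decay of $\eta_z$ and \eqref{eq:eps}.

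With $\chi'$ held fixed, the motion of the cells changes $\Pi_1$ by $\lesssim\ell^2\Psi(z)$, by Lemma~\ref{lem:face}(b). It changes $\Pi_2$ by $\lesssim\ell^2\Psi(z)$, by Lemma~\ref{lem:face}(c) and \eqref{eq:eps}. Finally, \eqref{eq:dT}, \eqref{eq:ibp} and \eqref{eq:conv} give $|\Delta\Pi_3|+|\Delta\Pi_4|\lesssim\ell^2\tau_y(z)^{d-1}$. This proves \eqref{eq:dPi}. As $t^{1/d-1}$ is integrable, \eqref{eq:R}, \eqref{eq:dIsum} and \eqref{eq:dPi} yield \eqref{eq:P2}.

\emph{Step 5: proof of \eqref{eq:P3}.} By the Efron--Stein inequality and \eqref{eq:dI},
\[
\Var(I^r\mid U_i)\lesssim n\ell^4(r/\ell)^{2-2\gamma}\int_\Omega\Bigl(\frac{\ell}{r+|y-z|}\Bigr)^{2d-2}dy\lesssim\ell^4(\ell/r)^{d-4+2\gamma}.
\]
Let $M'\ge1$. In \eqref{eq:R}, the terms $H(z,z)/n$ and $\Pi$, the shells with $r\le\ell M'$, and the conditional means \eqref{eq:mean} of the other shells are together $\lesssim\ell^2M'$. What remains has $L^2$ norm $\lesssim\ell^2M'^{-\gamma}$. Taking $M'=\max\{1,M(\log n)^{-C}\}$ proves \eqref{eq:P3}.

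\emph{Step 6: one sample.} Here $T_Y=T$, so $e_Y$, $w_Y^\lin$, $w_Y^\rem$ and $I$ vanish. The function $\beta_{jl}$ is smooth, with $|\beta_{jl}|+\ell|\nabla\beta_{jl}|\le C\ell^2$ near the face, so it can be absorbed into $\varphi$ in Lemma~\ref{lem:face}(c). Steps 1 and 4 then give all three bounds.
\end{proof}

\end{document}
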